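\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\codim}{codim}

\title[Log resolutions up to bounded discrepancy]{On Log Resolutions up to Bounded Discrepancy in Positive Characteristic}
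\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a sharply $F$-pure or uniformly klt pair of any dimension in characteristic $p>0$, or a pair reached from one by steps of the Minimal Model Program. For every $C$, we construct a projective birational model that is a log resolution at the center of every divisor of log discrepancy at most $C$. It follows, with no assumption on resolution of singularities, that the lc places of these pairs are the monomial places of one finite complex and that their minimal log discrepancy is a constructible function. When $X$ is smooth, this function is lower semicontinuous.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The singularities of the Minimal Model Program (MMP) are defined by infinitely many inequalities, one for each divisor over a variety. A log resolution reduces them to finitely many, and the basic finiteness properties of discrepancies are all proved in this way. In positive characteristic, log resolutions are known to exist only up to dimension three \cite{CP}, and results in higher dimension often take them as a hypothesis (see for instance \cite{HWi}). Alterations \cite{dJ} are no substitute, because wild ramification changes discrepancies.

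Some partial replacements are known. Knaf and Kuhlmann \cite{KK} uniformize one Abhyankar valuation at a time (see also \cite{Te13}). N\'eron's smoothening process \cite[Chapter 3]{BLR} treats arcs that have bounded contact with the singular locus. For sharply $F$-pure pairs, Schwede \cite{Sch09, Sch10} proved that there are finitely many centers of $F$-purity, and hence finitely many lc centers. This says little about the divisors lying over those centers, whose contact with the singular locus can be unbounded.

Our main result provides a single model that works for all divisors of bounded log discrepancy.

\begin{theorem}\label{T1}
Let $(X,\Delta)$ be a quasi-projective log pair of any dimension over an algebraically closed field of characteristic $p>0$. Suppose that one of the following holds:
\begin{enumerate}
\item $(X,\Delta)$ is sharply $F$-pure;
\item $(X,\Delta)$ is uniformly klt;
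\item $(X,\Delta)$ is obtained by finitely many steps of a log MMP from a pair as in \textup{(1)} or \textup{(2)}, for example from a log smooth pair.
\end{enumerate}
More generally, it is enough that $(X,\Delta)$ be controlled \textup{(}Definition \ref{D3}\textup{)}.

Then for every real number $C$ there are a projective birational morphism $f\colon Y\to X$, with $Y$ normal, and a smooth open subset $U\subseteq Y$ such that:
\begin{itemize}
\item the $f$-exceptional divisors and the components of $f_*^{-1}\Delta$ form a simple normal crossing divisor on $U$;
\item every divisor $E$ over $X$ with log discrepancy $a(E;X,\Delta)\le C$ has its center in $U$.
\end{itemize}
\end{theorem}

Taking $C=0$ or $C=1$ gives the following.

\begin{corollary}[cf. {\cite[Proposition 2.36]{KM}}]\label{C1}
Let $(X,\Delta)$ be as in Theorem \ref{T1}.
\begin{enumerate}
\item There are a smooth variety $U$ with a birational morphism to $X$ and a simple normal crossing divisor $B\subset U$ such that the lc places of $(X,\Delta)$ are exactly the divisors that are monomial at a stratum of $B$. In particular, there are finitely many lc centers.
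\item If $(X,\Delta)$ is klt, then only finitely many exceptional divisors over $X$ have log discrepancy at most $1$.
\end{enumerate}
\end{corollary}

In 1999, Ambro \cite{Amb} showed in characteristic zero that the minimal log discrepancy is a constructible function of the point, and conjectured that it is lower semicontinuous. Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY} proved the conjecture on smooth varieties by means of jet schemes. Their formula for the minimal log discrepancy remains true in characteristic $p$ \cite{IR}. However, it is an infimum over jets of all orders, and their bound on the order comes from a log resolution. Ishii \cite{Ish} studied this obstacle for Mather--Jacobian discrepancies. Theorem \ref{T1} removes it for the pairs above.

\begin{corollary}[cf. \cite{Amb}]\label{C2}
Let $(X,\Delta)$ be as in Theorem \ref{T1}. The function $x\mapsto\mld_x(X,\Delta)$ on the closed points of $X$ takes finitely many values, and its level sets are constructible.
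\end{corollary}

\begin{corollary}[cf. \cite{EMY}]\label{C3}
If moreover $X$ is smooth, then this function is lower semicontinuous.
\end{corollary}

\begin{remark}
A controlled pair is log canonical. Conversely, a log canonical pair that has a log resolution is controlled, so the two classes are expected to coincide. We do not prove this, and so we do not obtain Theorem \ref{T1} for every log canonical pair. Also, $Y$ depends on $C$ and may be singular outside $U$.
\end{remark}

\begin{proof}[Sketch of the proof of Theorem \ref{T1}]
The main case is that of a pair with a Frobenius splitting $\varphi$. Each rational function $c$ with $\varphi(c)=1$ gives a lower bound for all log discrepancies. We consider the valuations, of arbitrary rank, at which none of these bounds is positive. Duality shows that the function field has no defect over its subfield of $p$-th powers at such a valuation. By compactness, all of them are then monomial with respect to finitely many transcendence bases.

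We uniformize these valuations on finitely many charts and patch the charts inside a toric variety. On the resulting model, the order of a divisor along the locus that is not log smooth is at most a constant times its log discrepancy. Finally, an embedded form of N\'eron's process resolves the model at all divisors for which this order is bounded.
\end{proof}

\section{Preliminaries}

\subsection{Definitions}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $K$ is a function field over $k$ of transcendence degree $n\ge1$. Varieties are integral and separated. A \emph{model} is a variety with function field $K$. We abbreviate simple normal crossing to snc.

A \emph{valuation} is a Krull valuation $v$ of $K$, of any rank, that is trivial on $k$. We identify it with its ring $\cO_v$. Its \emph{center} on a model is the scheme point whose local ring is dominated by $\cO_v$, if there is one. The center of a divisor $E$ is that of $\ord_E$. A valuation is \emph{Abhyankar} if its rational rank and the transcendence degree of its residue field add up to $n$.

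The valuation rings form a closed subset of $\{0,1\}^K$, hence a compact space. We always use this topology. The condition $v(g)\ge0$ is open and closed, and so is the condition of having a center on a given model.

\begin{definition}\label{D1}
A \emph{log pair} $(X,\Delta)$ consists of a normal variety and a $\Q$-divisor with coefficients in $[0,1]$ for which $K_X+\Delta$ is $\Q$-Cartier. We write $a(E;X,\Delta)$ for the log discrepancy of a divisor $E$ over $X$, and call $E$ an \emph{lc place} if it is zero. For a closed point $x$, the number $\mld_x(X,\Delta)$ is the infimum of the log discrepancies of the divisors with center $x$.
\end{definition}

\begin{definition}\label{D2}
A log pair is \emph{sharply $F$-pure} if, Zariski locally, there are $q=p^e>1$ and an $\cO_X$-linear map
\[
\varphi\colon F^e_*\cO_X(\lceil(q-1)\Delta\rceil)\longrightarrow\cO_X\quad\text{with}\quad\varphi(1)=1.
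\]
It is \emph{uniformly klt} if, for every affine open $X'\subseteq X$ and every nonzero $g\in\cO(X')$, there is $\epsilon>0$ with $a(E;X,\Delta)\ge\epsilon\ord_E(g)$ for all $E$ over $X'$.
\end{definition}

Log smooth pairs are sharply $F$-pure. Strongly $F$-regular pairs are uniformly klt. So is $(X,c\Delta)$ whenever $X$ is smooth, $(X,\Delta)$ is log canonical and $0\le c<1$ is rational.

\begin{definition}\label{D3}
A log pair $(X,\Delta)$ is \emph{controlled} if there are finitely many log pairs $(X_\alpha,\Delta_\alpha)$ with the same function field, each sharply $F$-pure or uniformly klt, with the following property. For every divisor $E$ over $X$ there is an $\alpha$ such that $E$ has a center on $X_\alpha$ and
\[
a(E;X_\alpha,\Delta_\alpha)\le a(E;X,\Delta).
\]
\end{definition}

Steps of a log MMP do not decrease discrepancies, by the negativity lemma \cite[Lemmas 3.38 and 3.39]{KM}. Thus all three cases of Theorem \ref{T1} are controlled. A log canonical pair with a log resolution is controlled by the effective part of its crepant pullback.

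\begin{definition}\label{D4}
Let $v$ be a valuation, and put
\[
\gr K=\bigoplus_\gamma\{v\ge\gamma\}/\{v>\gamma\}.
\]
A basis $(e_i)$ of a vector subspace of $K$ over a subfield is \emph{orthogonal} if $v(\sum a_ie_i)=\min v(a_ie_i)$ for all coefficients $a_i$. Let $t=(t_1,\dots,t_n)\in(K^*)^n$.
\begin{enumerate}
\item We call $v$ \emph{$t$-monomial} if the initial forms of the $t_i$ in $\gr K$ are algebraically independent over $k$. Such a valuation is Abhyankar.
\item We call $v$ \emph{$t$-orthogonal} if the monomials $t^\beta$ with $0\le\beta_i<p$ form an orthogonal basis of $K$ over $K^p$.
\end{enumerate}
\end{definition}

By repeated use of Frobenius, condition (2) is unchanged if $p$ is replaced by any power $q>1$ of $p$. As $k\subseteq K^q$ for every $q$, condition (2) implies condition (1).

We write $\dlog t=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n}$. If $v$ is $t$-orthogonal, the derivations $t_i\partial/\partial t_i$ are diagonal in the basis $(t^\beta)$, with eigenvalues in $\mathbb F_p$. Hence they do not decrease $v$, and
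\begin{equation}\label{e1}
v\left(\frac{\dlog x}{\dlog t}\right)\ge0\quad\text{for all }x\in(K^*)^n.
\end{equation}

\subsection{Related Results}
We collect here the known results used in the proofs. The first is local uniformization for Abhyankar valuations. Its separability hypothesis is automatic because $k$ is perfect.

\begin{theorem}[{\cite[Theorem 1.1]{KK}}]\label{KKthm}
Let $v$ be an Abhyankar valuation and $G\subset\cO_v\setminus\{0\}$ a finite set. There are a smooth model $U$ on which $v$ has a center $y$, and a regular system of parameters of $\cO_{U,y}$, such that every element of $G$ is a unit times a monomial in these parameters.
\end{theorem}

Next, let $U$ be smooth and let $\sum b_iB_i$ have snc support, with all $b_i\le1$. For a non-generic point $y\in U$, the least log discrepancy of a divisor with center $y$ is
\begin{equation}\label{e2}
\codim y-\sum_{y\in B_i}b_i,
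\end{equation}
and it is attained by the order of vanishing at $y$ (see \cite[Section 2.1]{Kol}).

The last result is needed only for Corollary \ref{C3}.

\begin{theorem}[\cite{IR}; see also \cite{EMY, Zhu}]\label{jets}
Let $X$ be smooth and let $(X,\Delta=\sum_{i=1}^rc_iD_i)$ be log canonical. For a closed point $x$ and $m\in\Z_{\ge0}^r$, put
\[
s_m(x)=\codim\{\gamma:\gamma(0)=x,\ \ord_\gamma D_i\ge m_i\text{ for all }i\}-\sum c_im_i,
\]
where the codimension is taken in the arc space of $X$. Then $\mld_x(X,\Delta)=\inf_ms_m(x)$. If $E$ has center $x$ and $m_i=\ord_ED_i$, then $s_m(x)\le a(E;X,\Delta)$.
\end{theorem}

\section{Lemmas and Propositions}

A map $\varphi$ as in Definition \ref{D2} extends to an additive map $\varphi\colon K\to K$ with $\varphi(g^qh)=g\varphi(h)$ and $\varphi(1)=1$. We call any such map a \emph{splitting} of $K$. We begin with a variant of the argument of Hara and Watanabe \cite{HWa} that $F$-pure pairs are log canonical. Canton \cite{Can} studies log discrepancies of real valuations through maps of this kind.

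\begin{lemma}\label{l1}
Let $(X,\Delta)$ be an affine log pair and let $\varphi$ be as in Definition \ref{D2}. If $c\in K$ satisfies $\varphi(c)=1$, then
\[
\ord_E(c)\le(q-1)\,a(E;X,\Delta)
\]
for every divisor $E$ over $X$.
\end{lemma}

\begin{proof}
The map $\varphi$ corresponds to a section of $\cO_X((1-q)K_X)$ with divisor $(q-1)\Delta_\varphi$, where $\Delta_\varphi\ge\Delta$ (see \cite[Section 3]{Sch09}). Put $a=a(E;X,\Delta_\varphi)$. Then $a\le a(E;X,\Delta)$ and $(q-1)a\in\Z$.

Let $s$ be a uniformizer of the valuation ring $R$ of $E$, and let $\Phi$ generate $\operatorname{Hom}_R(F^e_*R,R)$. The section above has order $(q-1)(1-a)$ along $E$, so
\[
\varphi(g)=\Phi\big(us^{(q-1)(1-a)}g\big)
\]
for a unit $u\in R$. If $\ord_E(c)\ge(q-1)a+1$, then $\varphi(c)\in\Phi(s^qR)\subseteq sR$. This contradicts $\varphi(c)=1$.
\end{proof}

For a splitting $\varphi$, we consider the closed set of valuations
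\[
\cL_\varphi=\{v: v(c)\le0\text{ for every }c\in K\text{ with }\varphi(c)=1\}.
\]
The next lemma shows that it consists of Abhyankar valuations. It is related to the work of Datta and Smith \cite{DS} on $F$-finite valuation rings, and goes in the opposite direction to Datta's theorem \cite{Dat} that Abhyankar valuation rings are Frobenius split.

\begin{lemma}\label{l2}
There are finitely many tuples $t^{(1)},\dots,t^{(r)}\in(K^*)^n$ such that every $v\in\cL_\varphi$ is $t^{(i)}$-orthogonal for some $i$.
\end{lemma}

\begin{proof}
The map $\psi(g)=\varphi(g)^q$ is a $K^q$-linear functional on $K$. By counting dimensions, every nonzero $K^q$-linear functional has the form $g\mapsto\psi(wg)$ with $w\in K^*$. Let $v\in\cL_\varphi$. Taking $c=g/\psi(g)$ when $\psi(g)\ne0$, we get
\begin{equation}\label{e3}
v(\psi(g))\ge v(g)\quad\text{for all }g\in K.
\end{equation}

We first construct an orthogonal basis of $K$ over $K^q$. Say that a $K^q$-subspace $H\subseteq K$ has property $(*)$ if, for every nonzero functional $\lambda\colon H\to K^q$, there is $h\in H$ with
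\[
\lambda(h)=1\quad\text{and}\quad v(\lambda(g)h)\ge v(g)\text{ for all }g\in H.
\]
By \eqref{e3}, $K$ has this property: for $\lambda=\psi(w\,\cdot)$ take $h=1/w$.

Suppose that $H\neq0$ has $(*)$. Choose $\lambda$ and $h$ as above, and put $H'=\ker\lambda$. The projection $\rho(g)=g-\lambda(g)h$ onto $H'$ does not decrease $v$, so the sum $H=K^qh\oplus H'$ is orthogonal. Given a nonzero functional $\lambda'$ on $H'$, apply $(*)$ to $\lambda'\circ\rho$ to obtain $h'\in H$. Then $\lambda'(\rho(h'))=1$ and $v(\rho(h'))\ge v(h')$. Hence $H'$ has $(*)$, and induction on the dimension gives an orthogonal basis of $K$.

It follows that $\gr K$ has rank $q^n$ over $\gr K^q$. By Frobenius, all steps of the tower $\gr K\supseteq\gr K^p\supseteq\dots\supseteq\gr K^q$ have the same rank, which is therefore $p^n$. Nonzero homogeneous elements of these rings are invertible. So, as for fields, adjoining a new homogeneous element to a graded ring between $\gr K^p$ and $\gr K$ multiplies its rank by $p$. After adjoining the initial forms of $n$ elements $t_1,\dots,t_n$, we reach $\gr K$. Thus $v$ is $t$-orthogonal.

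We claim that the same $t$ works on a neighborhood of $v$ in $\cL_\varphi$. Let $\pi(g)\in K^q$ be the coefficient of $1$ when $g$ is written in the basis $t^\beta$, $0\le\beta_i<q$. Write $\psi=\pi(w\,\cdot)$. Then $\pi(w)=1$, so $v(w)\le0$ by orthogonality. If $v'\in\cL_\varphi$ also satisfies $v'(w)\le0$, then \eqref{e3} for $v'$ gives
\[
v'(\pi(g))=v'(\psi(g/w))\ge v'(g).
\]
The coefficient of $t^\beta$ in $g$ is $\pi(gt^{-\beta})$, so $v'$ is $t$-orthogonal. This proves the claim, and the lemma follows from the compactness of $\cL_\varphi$.
\end{proof}

Next, we uniformize all of these valuations on one model. The patching uses the idea of a tropical compactification \cite{Tev}. For the polyhedral structure of such sets of monomial valuations, compare \cite{Duc}.

\begin{lemma}\label{l3}
Let $X$ be a quasi-projective model, let $t^{(1)},\dots,t^{(r)}\in(K^*)^n$, and let $G\subset K^*$ be finite. Let $\Sigma$ be the set of valuations that have a center on $X$ and are $t^{(i)}$-monomial for some $i$. Then there is a normal model $Y$, projective over $X$, with the following property. At the center $y$ of any $v\in\Sigma$, the ring $\cO_{Y,y}$ has a regular system of parameters in which every element of $G$ is a unit times a Laurent monomial.
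\end{lemma}

\begin{proof}
Add the entries of all $t^{(i)}$ to $G$. The set $\Sigma$ is closed, hence compact. By Theorem \ref{KKthm}, there are finitely many smooth affine models $W\to X$, which we call charts, such that every $v\in\Sigma$ has a center on one of them. Each chart carries functions $x_j$ cutting out the components of an snc divisor, and on it every element of $G$ is a unit times a Laurent monomial in the $x_j$.

Suppose that $v\in\Sigma$ has center $\eta$ on a chart $W$, and that $x_1,\dots,x_s$ are the functions vanishing at $\eta$. The subring of $\gr K$ generated by $\kappa(\eta)$ and the initial forms of $x_1^{\pm1},\dots,x_s^{\pm1}$ contains the initial forms of $G$, so it has transcendence degree at least $n$ over $k$. On the other hand, $\operatorname{trdeg}_k\kappa(\eta)\le n-s$. Therefore $\eta$ is the generic point of a stratum (or of $W$), and
\begin{equation}\label{e4}
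\begin{gathered}
\text{the initial forms of }x_1,\dots,x_s\text{ are}\\
\text{algebraically independent over }\kappa(\eta).
\end{gathered}
\end{equation}
In particular, only finitely many pairs $(W,\eta)$ occur.

For each chart choose nonzero generators of $\cO(W)$ that include the $x_j$. They embed $W$ in the product of $X$ and a projective space; let $\overline W$ be the closure. Let $f_1,\dots,f_N$ be the list of all the generators of all the charts.

Fix $(W,\eta)$ and write each $f_l$ as a quotient $g_l/g_l'$ of elements of $\cO_{W,\eta}$, with $x_j$ written as $x_j/1$. Every nonzero $g\in\cO_{W,\eta}$ is a finite sum $\sum u_\beta x^\beta$ with distinct exponents and unit coefficients. Indeed, by faithful flatness $g$ lies in the monomial ideal generated by the terms of its expansion in the completion, and we may take the $x^\beta$ to be the minimal generators of this ideal. For $a\in\R_{\ge0}^s$, put $\nu_a(g)=\min_\beta\langle a,\beta\rangle$, and define
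\[
\iota\colon\R^s_{\ge0}\to\R^N,\qquad \iota(a)=\big(\nu_a(g_l)-\nu_a(g_l'))_l.
\]
This map is given by an integer matrix on each cone of a finite rational subdivision. The projection onto the coordinates belonging to $x_1,\dots,x_s$ is a left inverse of it.

Choose a smooth projective fan in $\R^N$ such that, for every $(W,\eta)$, the image of each of these cones is a union of cones of the fan. We also require that its toric variety $P$ map to each of the projective spaces used above. Such a fan is obtained by resolving the fan of a sufficiently large rational hyperplane arrangement. Let $Y'\subseteq X\times P$ be the closure of the graph of $(f_1,\dots,f_N)$. It maps to every $\overline W$.

Let $v\in\Sigma$ have center $\eta\in W$. The cones of the fan that lie in the image of $\iota$ pull back to a subdivision of $\R^s_{\ge0}$. This subdivision is smooth, because on each of its cones both $\iota$ and its inverse are integral. By properness of the corresponding toric morphism, it has a cone $\tau$ such that $v(x^m)\ge0$ for all $m\in\tau^\vee\cap\Z^s$, with equality exactly when $m\in\tau^\perp$. Let $R$ be the localization of
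\[
\cO_{W,\eta}[x^m:m\in\tau^\vee\cap\Z^s]
\]
at the center of $v$. By \eqref{e4}, the residue field of $R$ is the fraction field of $\kappa(\eta)[\tau^\perp\cap\Z^s]$, and its maximal ideal is generated by $\dim\tau$ Laurent monomials in the $x_j$. This residue field has transcendence degree $n-\dim\tau$. So $R$ is regular, these monomials are regular parameters, and the elements of $G$ have the required form.

It remains to show that $R$ is the local ring of $Y'$ at the center $y$ of $v$. Let $g=\sum u_\beta x^\beta$ be one of the $g_l$ or $g_l'$. On $\tau$, the minimum defining $\nu_a(g)$ is attained by a single exponent $\beta_0$. Hence $g/x^{\beta_0}\in R$, and its residue is nonzero by \eqref{e4}. Thus each $f_l$ is a unit of $R$ times $x^{m_l}$, where $m_l$ gives the $l$-th coordinate of $\iota$ on $\tau$. It follows that $\operatorname{Spec}R$ maps to the affine open subset of $P$ defined by $\iota(\tau)$, and that $R$ dominates $\cO_{Y',y}$.

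Conversely, $\cO_{Y',y}$ contains $\cO_{W,\eta}$, since $Y'$ maps to $\overline W$. It also contains $x^m$ for $m\in\tau^\vee\cap\Z^s$, since this is a character of the torus of $P$ that is nonnegative on $\iota(\tau)$. Therefore $\cO_{Y',y}=R$, and we take $Y$ to be the normalization of $Y'$.
\end{proof}

Combining the three lemmas, we obtain a model on which contact with the bad locus is bounded by the log discrepancy.

\begin{proposition}\label{p1}
Let $(X,\Delta)$ be a controlled quasi-projective log pair. There are a normal model $Y_0$, projective over $X$, a smooth dense open subset $U_0\subseteq Y_0$, and a constant $N>0$ with the following properties.
\begin{enumerate}
\item The union $D$ of the exceptional divisors and the support of the strict transform of $\Delta$ is snc on $U_0$.
\item The ideal $\fb$ of $Y_0\setminus U_0$ satisfies $\ord_E(\fb)\le N\,a(E;X,\Delta)$ for every divisor $E$ over $X$.
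\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that the pairs $(X_\alpha,\Delta_\alpha)$ of Definition \ref{D3} are affine, and that each of them either is uniformly klt or has a map $\varphi_\alpha$ as in Definition \ref{D2}. Let $t^{(1)},\dots,t^{(r)}$ be all the tuples given by Lemma \ref{l2} for the $\varphi_\alpha$.

Cover $X$ by finitely many affine open sets. On each of them choose a function $g\ne0$ whose nonvanishing locus is smooth, is disjoint from $\Delta$, and carries a nowhere vanishing $n$-form $\omega$. Let $G$ consist of all the functions $g$ and $\omega/\dlog t^{(i)}$. Let $Y_0$ be given by Lemma \ref{l3}, and let $U_0$ be the largest smooth open subset on which $D$ is snc.

We claim that if $v\in\cL_{\varphi_\alpha}$ has a center $y$ on $Y_0$, then $y\in U_0$. Choose $t=t^{(i)}$ such that $v$ is $t$-orthogonal, and let $x_1,\dots,x_d$ be the parameters at $y$ given by Lemma \ref{l3}. By the first line of the proof of that lemma, the entries of $t$ are also units times Laurent monomials in them. Add units $x_{d+1},\dots,x_n$ lifting a separating transcendence basis of $\kappa(y)$. The $dx_j$ form a basis of the differentials at $y$, so $\dlog t/\dlog x\in\cO_{Y_0,y}$. By \eqref{e1}, this ratio is a unit.

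Now take $g$ and $\omega$ for an affine open set containing the image of $y$. We have shown that, near $y$, the divisors of $g$ and $\omega$ are supported on $x_1\cdots x_d=0$. Any other prime divisor through $y$ therefore has its center on $X$ in $\{g\ne0\}$, and $\omega$ has order zero along it. So it is neither exceptional nor a component of the strict transform of $\Delta$. This proves the claim.

For (2), it is enough to bound $\ord_E(\fb)$ by a constant times $a(E;X_\alpha,\Delta_\alpha)$, for each $\alpha$ and all $E$ with a center on both $X$ and $X_\alpha$.

Suppose that $(X_\alpha,\Delta_\alpha)$ is uniformly klt. On each member of a finite affine cover of $Y_0$, choose a nonzero section of $\fb$ and write it as $h/h'$ with $h,h'\in\cO(X_\alpha)$. For $E$ centered in this member we have $\ord_E(\fb)\le\ord_E(h)$, which gives the bound.

Suppose instead that we have $\varphi=\varphi_\alpha$. Let $v$ be a valuation with center in $Y_0\setminus U_0$. Choose an affine neighborhood $W$ of the center and $b\in\fb(W)$ with $\fb\cO_v=b\cO_v$. The ideal $\mathfrak p=\sqrt{b\cO_v}$ is prime, and it is the maximal ideal of the valuation ring $(\cO_v)_{\mathfrak p}$. This ring is also centered in $Y_0\setminus U_0$, so by the claim it does not belong to $\cL_\varphi$. Hence there is $c\in\mathfrak p$ with $\varphi(c)=1$, and $c^j\in b\cO_v$ for some $j\ge1$.

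The valuations $v'$ with a center on $W$ and with $v'(c^j/b)\ge0$ form a neighborhood of $v$. For a divisor $E$ over $X_\alpha$ in this neighborhood, Lemma \ref{l1} gives
\[
\ord_E(\fb)\le\ord_E(b)\le j\ord_E(c)\le j(q-1)\,a(E;X_\alpha,\Delta_\alpha).
\]
The set of valuations centered in $Y_0\setminus U_0$ is compact, so finitely many such neighborhoods cover it. For $E$ centered in $U_0$, we have $\ord_E(\fb)=0\le a(E;X_\alpha,\Delta_\alpha)$, by Lemma \ref{l1} with $c=1$.
\end{proof}

We turn to the divisors for which $\ord_E(\fb)$ is bounded. The next two lemmas adapt N\'eron's smoothening process to our setting. For a closed subvariety $S$ of a model $Y$, let $\cJ_S\subseteq\cO_Y$ be the preimage of the Fitting ideal $\operatorname{Fitt}_{\dim S}\Omega_{S/k}\subseteq\cO_S$. Its zero set is the singular locus of $S$.

\begin{lemma}[cf. {\cite[Section 3.3]{BLR}}]\label{l4}
Let $T$ be a smooth closed subvariety of the singular locus of $S$, such that $\Omega_S|_T$ is locally free. Let $Y'\to Y$ be the blow-up of $T$, and let $S'$ be the strict transform of $S$. Then $\cJ_S\cO_{Y'}\subseteq I_T\cdot\cJ_{S'}$.
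\end{lemma}

\begin{proof}
The statement is local, and after embedding $Y$ in a smooth variety we may assume that $Y$ is smooth. Let $c$ be the codimension of $S$. The ideal $\cJ_S$ is generated by generators $f_j$ of $I_S$ and the $c\times c$ minors of their Jacobian matrix.

The image of $I_S\to\Omega_Y|_T$ is a subbundle of some rank $r<c$. Since $I_T/I_T^2$ injects into $\Omega_Y|_T$, we can choose the generators so that $f_j\in I_T^2$ for $j>r$. Put $m_j=1$ for $j\le r$ and $m_j=2$ for $j>r$.

On the chart of $Y'$ where $h\in I_T$ generates $I_T\cO_{Y'}$, we have $f_j'=f_j/h^{m_j}\in I_{S'}$. In particular, $f_j\in h\cJ_{S'}$. For a derivation $\partial$ of $\cO_Y$, the derivation $h\partial$ is regular on this chart, and
\[
h\partial f_j'=h^{1-m_j}\partial f_j-m_jf_j'\,\partial h.
\]
So, for a set $A$ of $c$ indices and derivations $\partial_1,\dots,\partial_c$,
\[
h^{c-\sum_{j\in A}m_j}\det(\partial_if_j)\equiv\det(h\partial_if_j')\pmod{I_{S'}}.
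\]
The right side lies in $\cJ_{S'}$. The exponent of $h$ on the left is negative, since $r<c$. Hence $\det(\partial_if_j)\in h\cJ_{S'}$.
\end{proof}

Let $Y$ be a model with a finite list of closed subvarieties, and let $\cE$ be a set of divisors over $Y$. We consider three kinds of nonzero ideals $\cJ$, each with a rule for its transform $\cJ'$ under the blow-up $Y'\to Y$ of a reduced closed subset $T\subseteq V(\cJ)$:
\begin{enumerate}
\item[(i)] $\cJ=\cJ_S$ and $\cJ'=\cJ_{S'}$, for a listed subvariety $S$;
\item[(ii)] $\cJ=I_{S_1}+I_{S_2}$ and $\cJ'=I_{S_1'}+I_{S_2'}$, for listed subvarieties neither of which contains the other;
\item[(iii)] $\cJ$ is arbitrary and $\cJ'=(I_T\cO_{Y'})^{-1}\cJ\cO_{Y'}$.
\end{enumerate}
Listed subvarieties are replaced by their strict transforms. In case (iii), the components of the preimage of $T$ are added to the list.

Let $T^\circ$ be the set of points $y\in T$ near which $T$ is smooth, $T$ is contained in every listed subvariety through $y$, and, in case (i), $\Omega_S|_T$ is free. This is a dense open subset of $T$. We call the blow-up \emph{admissible} if every center of a member of $\cE$ that lies in $T$ lies in $T^\circ$.

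\begin{lemma}[cf. {\cite[Section 3.4]{BLR}}]\label{l5}
Suppose that $\ord_E(\cJ)\le M$ for all $E\in\cE$. After finitely many admissible blow-ups, the transform of $\cJ$ is the unit ideal at the center of every $E\in\cE$.
\end{lemma}

\begin{proof}
Over $T^\circ$ we have $\cJ\cO_{Y'}\subseteq I_T\cJ'$. This is Lemma \ref{l4} in case (i), and it is clear in the other cases. So an admissible blow-up lowers $\ord_E(\cJ)$ if $E\in\cE$ is centered in $T$, and leaves it unchanged otherwise.

We use induction on the integer $M$, and prove in addition that all the blown-up sets can be taken to lie over the closure $Z$ of the set of centers of $\cE$. There is nothing to do if $M=0$. Otherwise, put $T_1=Z\cap V(\cJ)$ and $T_{i+1}=T_i\setminus T_i^\circ$, so that $T_{s+1}=\emptyset$ for some $s$. Let $\cE_i$ consist of the members of $\cE$ centered in $T_i^\circ$.

We treat $i=s,s-1,\dots,1$ in turn. Suppose that all blow-ups so far lie over $T_{i+1}$, and that the current ideal is trivial at the centers of $\cE_j$ for all $j>i$. The model is unchanged along $T_i^\circ$. Blow up the closure of $T_i^\circ$. The order of the ideal on $\cE_i$ is now at most $M-1$, and we apply the induction hypothesis to $\cE_i$.

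Each set blown up at this stage lies over $T_i$ and in the zero set of the current ideal. So it contains no center of a member of $\cE\setminus\cE_i$, and the blow-ups are admissible for all of $\cE$. After the stage $i=1$, the ideal is trivial at every center.
\end{proof}

\begin{proposition}\label{p2}
Let $Y_0$ be a model, $D\subset Y_0$ a reduced divisor, and $U_0$ a smooth dense open subset on which $D$ is snc. Let $\fb$ be the ideal of $Y_0\setminus U_0$. For every $M$ there is a model $Y$, projective over $Y_0$ and isomorphic to it over $U_0\setminus D$, with the following property. At the center of every divisor $E$ with $\ord_E(\fb)\le M$, the variety $Y$ is smooth and the preimage of $D\cup V(\fb)$ is an snc divisor.
\end{proposition}

\begin{proof}
Let $\cE$ be the set of these divisors. We say that a property holds \emph{along $\cE$} if it holds near the center of each member of $\cE$. We keep the same names for strict transforms, and write $Y$ for the current model.

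An ideal on $Y$ that is trivial over $U_0$ contains a power of $\fb\cO_Y$, so its order is bounded on $\cE$. Lemma \ref{l5} thus applies to such an ideal, and it does not change $Y$ over $U_0$.

Let $\mathcal S$ be the set of closures of the strata of $D\cap U_0$. We list $Y$ and the members of $\mathcal S$. An admissible blow-up preserves the smoothness of a listed subvariety along $\cE$, since near each center on this subvariety it blows up a smooth subvariety of it, or nothing. By applying case (i) of Lemma \ref{l5} to each in turn, we may assume that $Y$ and all members of $\mathcal S$ are smooth along $\cE$.

Next, we blow up the strata in order of increasing dimension $d=0,\dots,n-1$. We keep track of a divisor $F$, initially empty, and list its components together with the strata not yet blown up. At the start of stage $d$, the following will hold:
\begin{enumerate}
\item[(a)] Over $U_0$, the model is the successive blow-up of the strata of dimension less than $d$, and $F$ is the preimage of their union.
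\item[(b)] Along $\cE$, the model is smooth and $F$ is snc. Each $S\in\mathcal S$ of dimension at least $d$ has local equations which, together with those of the components of $F$ through the point, are part of a regular system of parameters.
\end{enumerate}

Admissible blow-ups preserve (b). Indeed, let $x$ and $z$ denote the equations of these components and of $S$ at a center lying in $T$. Since $T$ is smooth and lies in $\{x=z=0\}$, we can extend $(x,z)$ to parameters $(x,z,w)$ generating $I_T$. The assertion is then clear in the standard charts of the blow-up.

Over $U_0$, a stratum of dimension $d$ is now disjoint from every remaining stratum that does not contain it. By case (ii) of Lemma \ref{l5}, we can arrange that the same is true along $\cE$. Blow up the union of the strata of dimension $d$, and add to $F$ the divisor dominating each of them. Near a center, we are blowing up a single stratum $\{z_1=\dots=z_c=0\}$ transverse to $F$. Any given remaining stratum through that center is smooth and contains it, so we may take it to be $\{z_1=\dots=z_b=0\}$ with $b<c$. The standard charts give (a) and (b) for $d+1$. For $d=n-1$, this step adds the components of $D$ to $F$ and is an isomorphism along $\cE$.

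At this point $F$ is snc along $\cE$, and over $U_0$ it is the preimage of $D$. Apply case (iii) of Lemma \ref{l5} to $\fb\cO_Y$, listing the components of $F$. By the same computation in charts, the model stays smooth along $\cE$, and $F$ together with the new divisors stays snc along $\cE$. At the end, the preimage of $V(\fb)$ is, along $\cE$, the union of the new divisors. This completes the proof.
\end{proof}

\section{Main Theorem}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $Y_0$, $U_0$, $D$, $\fb$ and $N$ from Proposition \ref{p1}. Every divisor with $a(E;X,\Delta)\le C$ satisfies $\ord_E(\fb)\le NC$. Apply Proposition \ref{p2} with $M=NC$, and let $Y$ be the normalization of the resulting model. Normalizing does not change its smooth locus.

Let $U\subseteq Y$ be the open set on which $Y$ is smooth and the preimage of $D\cup V(\fb)$ is an snc divisor. It contains the centers of all divisors of log discrepancy at most $C$. Since $Y\to Y_0$ is an isomorphism over $U_0\setminus D$, this preimage contains the strict transform of $\Delta$ and every divisor that is exceptional over $X$. Hence these divisors are snc on $U$.
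\end{proof}

In the remaining proofs we write $K_U+\sum b_iB_i=f^*(K_X+\Delta)|_U$. The divisor $\sum B_i$ is snc, and $b_i\le1$ because $(X,\Delta)$ is log canonical.

\begin{proof}[Proof of Corollary \ref{C1}]
Apply Theorem \ref{T1} with $C=1$, and let $B$ be the sum of the $B_i$ with $b_i=1$. An lc place $E$ has its center in $U$. By \eqref{e2}, this center is the generic point of a stratum of $B$. Blowing up the stratum gives another snc pair, to which the same argument applies. After finitely many such blow-ups, $E$ appears as a divisor \cite[Lemma 2.45]{KM}. So $E$ is monomial at a stratum of $B$. Conversely, the monomial divisor with primitive integer weights $w_i$ along the $B_i$ has log discrepancy $\sum w_i(1-b_i)$, which vanishes if only components of $B$ occur. This proves (1).

Suppose that $(X,\Delta)$ is klt, so that all $b_i<1$. Let $E$ be an exceptional divisor of log discrepancy at most $1$. Only finitely many such $E$ are divisors on $U$. For the others, the center has codimension at least two, and \eqref{e2} shows that it is the generic point of a stratum of $\sum B_i$. As before, $E$ is monomial at this stratum. The inequality $\sum w_i(1-b_i)\le1$ has finitely many solutions in nonnegative integers, which proves (2).
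\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
We first show that $\mld_x(X,\Delta)$ is bounded above. It equals $n$ on a dense open subset of $X$. Let $Z\subsetneq X$ be a closed subvariety, and choose a divisor $E$ on a normal model that dominates $Z$. A general closed point $x\in Z$ lies under a general closed point of $E$. Blowing up the latter gives
\[
\mld_x(X,\Delta)\le a(E;X,\Delta)+n-1.
\]
By Noetherian induction, there is a constant $C$ with $\mld_x(X,\Delta)\le C$ for all closed points $x$.

Apply Theorem \ref{T1} with this $C$. Log discrepancies are nonnegative and have bounded denominators, so $\mld_x(X,\Delta)$ is attained by a divisor, whose center lies in $U$. Partition $U$ into the locally closed sets $B_I^\circ$ of points that lie on $B_i$ exactly for $i\in I$. By \eqref{e2},
\begin{equation}\label{e5}
\mld_x(X,\Delta)=\min_I\Big(n-\dim\big(B_I^\circ\cap f^{-1}(x)\big)-\sum_{i\in I}b_i\Big),
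\end{equation}
where $I$ runs over the subsets for which the intersection is nonempty. The result follows from Chevalley's theorem on fiber dimensions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Write $\Delta=\sum_{j=1}^rc_jD_j$, and keep the model of the previous proof. By \eqref{e2} and \eqref{e5}, each $\mld_x(X,\Delta)$ is computed by the order of vanishing at some point $y\in U$. Each divisor $f^*D_j|_U$ has snc support, so its multiplicity at $y$ is at most the sum of its coefficients. Let $M$ bound these sums. Theorem \ref{jets} gives
\[
\mld_x(X,\Delta)=\min_{m\in\{0,\dots,M\}^r}s_m(x)
\]
for every closed point $x$.

For such an $m$, the conditions $\ord_\gamma D_j\ge m_j$ define a closed subset of the scheme of $M$-jets of $X$ that is stable under rescaling of the parameter. Every irreducible component of its fiber over $x$ therefore contains the constant jet at $x$. By semicontinuity of the local fiber dimension along the section of constant jets, $s_m$ is lower semicontinuous. So is the minimum of these finitely many functions.
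\end{proof}

\end{document}
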